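\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\opt}{\textsc{Opt}}
\newcommand{\wt}{w}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}

\title{An $O(\sqrt{\log n})$-Competitive Deterministic Algorithm\\ for Online Bipartite Matching on a Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online bipartite matching on a line, $n$ servers are placed on the real line. Each arriving request must be assigned, at once and permanently, to an unused server, and the goal is to minimize the total distance. The best known competitive ratio, with or without randomization, has been $O(\log n)$ (Gupta and Lewi, ICALP'12; Raghvendra, SoCG'18), while every algorithm has ratio $\Omega(\sqrt{\log n})$ (Peserico and Scquizzato, ICALP'21).

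We give a deterministic $O(\sqrt{\log n})$-competitive algorithm. The optimal ratio is therefore $\Theta(\sqrt{\log n})$ for both deterministic and randomized algorithms. More generally, if the servers occupy $\ell\ge2$ distinct locations, our ratio is $O(\sqrt{\log \ell})$, however many servers each location holds.
\end{abstract}

\section{Introduction}

A dispatcher often has to commit a resource to a customer before knowing who will come next. The \emph{online metric bipartite matching problem} models this situation. A multiset $S$ of $n$ servers in a metric space is known in advance. A sequence $R$ of at most $n$ requests is revealed one by one, and each request must be matched to a free server before the next one appears. The cost $\wt(M)$ of a matching $M$ is the total length of its edges. An algorithm is \emph{$\alpha$-competitive} if its matching always satisfies
$$\wt(M)\le \alpha\,\wt(M_{\opt}),$$
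where $M_{\opt}$ is a cheapest matching of $R$ into $S$. In the \emph{adversarial model}, each request may depend on the algorithm's earlier decisions. A randomized algorithm may instead be evaluated, in expectation, against an \emph{oblivious} adversary who fixes $R$ in advance. We study the adversarial model on the real line.

For general metrics the optimal deterministic ratio is $2n-1$~\cite{kp,kmv}. If the servers occupy only $\ell$ locations, which is the online transportation problem, a ratio of $O(\ell)$ is achievable~\cite{hi}. On the line, Gupta and Lewi~\cite{gl} obtained a randomized ratio of $O(\log n)$, and Antoniadis et al.~\cite{abnps} obtained a deterministic ratio of $O(n^{0.585})$. Nayyar and Raghvendra~\cite{nr} proved that the deterministic Robust Matching algorithm of~\cite{r16} is $O(\log^2 n)$-competitive on the line. Raghvendra~\cite{r18} then showed that its ratio is $\Theta(\log n)$. To our knowledge, no better ratio has been found since. See the recent account of Harada~\cite{harada}, who obtains a constant ratio in the different model where $O(\sqrt{\log n})$ amortized reassignments per request are allowed.

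In the other direction, Antoniadis, Fischer and T\"onnis~\cite{aft} proved a lower bound of $\Omega(\log n)$ for a broad class of algorithms that are \emph{local}, meaning that they use only the history between the two free servers surrounding the request, and have limited left--right bias. For unrestricted algorithms, Peserico and Scquizzato~\cite{ps} proved that for every $n=2^i-1$, no randomized algorithm is $(\sqrt{\log_2(n+1)}/15)$-competitive against an oblivious adversary.

A preprint of Wang~\cite{wang} claims an unrestricted lower bound of $\Omega(\log n)$, which is incompatible with our result. The proof of its Lemma~1 treats the random choices that place a request as independent of the servers that are free when the request arrives. In that construction, however, the ``update phase'' makes the positions of \emph{earlier} requests depend on those choices, so the free servers can depend on them too.

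\subparagraph*{Overview of the TM-Algorithm:}
We view a matching as a flow along the line. Let $f$ be the flow of the optimal matching, and let $e$ be $f$ minus the flow of the current online matching. An algorithm that knew $e$ could always match in a direction that moves $e$ towards zero. Our Trimmed Mean algorithm (TM-Algorithm) guesses $e$ by rounding a trimmed mean of its \emph{own} flow over a dyadic interval next to the request. The guess is off by the rounded trimmed mean of $f$ over that interval. This error may be large, but we pay only for how much it \emph{changes} from one scale to the next. The rounding thresholds are chosen using information from distant parts of the line, so the algorithm is not local.

\subsection{Our Results and Techniques}

\begin{theorem}\label{thm:main}
Suppose the $n$ servers occupy $\ell\ge2$ distinct points of the line. The TM-Algorithm is deterministic, and on every sequence of at most $n$ requests it produces a matching $M$ with
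$$\wt(M)\le O(\sqrt{\log \ell})\,\wt(M_{\opt}).$$
In particular, it is $O(\sqrt{\log n})$-competitive.
\end{theorem}

By the lower bound of~\cite{ps}, this is optimal up to a constant factor, even among randomized algorithms. The proof has three parts.
\begin{itemize}
\item The trimmed means of $f$ change by only $O(\sqrt{\log\ell})\,\wt(M_{\opt})$ in total over all scales (Section~\ref{sec:means}). We apply the classical orthogonality of martingale differences to each level set of $f$. Trimming confines the changes at each scale to a set not much larger than the level set, which lets us pass from the $L^2$ norm to the $L^1$ norm.

\item For any choice of rounding thresholds, the online cost is at most a constant times $\wt(M_{\opt})$ plus a constant times the total change of the \emph{rounded} trimmed means (Section~\ref{sec:cost}). As in~\cite{r18}, we track intervals that grow and merge, and we group them into levels by length. A single random threshold now gives the optimal randomized ratio.

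\item A deterministic algorithm must keep its thresholds away from the values being rounded, and yet rarely change them. We achieve this with a van Emde Boas style decomposition of the dyadic tree and a chaining argument (Section~\ref{sec:labels}). Future requests corrupt some of the observations that guide this choice. The damage is at most half of the online cost and can be absorbed (Section~\ref{sec:analysis}).
\end{itemize}

\subparagraph*{Organization:}
Section~\ref{sec:algorithm} describes the algorithm. Section~\ref{sec:properties} proves its three main properties, and Section~\ref{sec:analysis} combines them to prove Theorem~\ref{thm:main}.

\section{Background and Algorithm Details}\label{sec:algorithm}

We call the $\ell$ server locations \emph{sites}, and begin with two standard simplifications. First, we treat every request as if it were at its nearest site. The total displacement is at most $\wt(M_{\opt})$, so the optimum at most doubles, and a ratio of $\alpha$ for the new instance gives $2\alpha+1$ for the original one. Second, for the analysis we assume $|R|=n$. Otherwise, append a request at each server left unused by $M_{\opt}$. This does not increase the optimum or decrease the online cost.

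Let $L=\log_2(4\ell)$, and let $H$ be the power of two with $L\le H<2L$. Scale and translate the line so that the leftmost site is $0$ and the smallest distance between sites is $16$. Let $\Lambda$ be the smallest integer such that $S\subset[0,2^{\Lambda-2}]$ and $H$ divides $\Lambda+1$.

We write $|E|$ for the length of a set $E\subset\mathbb{R}$ and $\|\cdot\|$ for the $L^1$ norm. The values of a step function at its breakpoints are ignored, and $\varphi(x-)$ and $\varphi(x+)$ denote one-sided limits.

\subparagraph*{Flows and gaps:}
In \emph{phase} $i$, the algorithm matches request $r_i$ to a server $s_i$. The edge is a \emph{right edge} if $s_i>r_i$ and a \emph{left edge} if $s_i<r_i$. The flow after phase $i$ is
$$f_i(x)=\#\{j\le i: r_j<x\}-\#\{j\le i: s_j<x\}.$$
The final flow $f=f_n$ depends only on $S$ and $R$. Every perfect matching has at least $|f(x)|$ edges over $x$, and the matching in sorted order has exactly that many. This gives the well-known identity (see~\cite{r18})
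$$\wt(M_{\opt})=\|f\|.$$

A request is \emph{pending} until it is matched, even if it has not yet arrived. A \emph{gap} is a maximal open interval containing no free server. The \emph{residual} $e$ is $f$ minus the current flow. Thus $e(x)$ is the number of pending requests to the left of $x$ minus the number of free servers to the left of $x$. Initially $e=f$, and finally $e=0$. The residual is used only in the analysis. It has the following properties.
\begin{enumerate}[label=(F\arabic*)]
\item On each gap, $e$ is nondecreasing. It jumps by at least one at each pending request in the gap, and nowhere else in the gap.
\item A right edge lowers $e$ by one between its endpoints. A left edge raises $e$ by one between its endpoints.
\end{enumerate}

\subparagraph*{Cells and trimmed means:}
A \emph{dyadic interval of level} $k\in\Z$ is an interval $(j2^k,(j+1)2^k)$ with $j\in\Z$. The \emph{cells} are the dyadic intervals of nonnegative level contained in $U=(0,2^\Lambda)$. They form a binary tree with root $U$, and $\widehat J$ denotes the parent of $J$. A cell $(\alpha,\alpha+h)$ is \emph{exposed} if there is no free server in $(\alpha-h,\alpha+2h)$. An exposed cell stays exposed, and its descendants are exposed as well. After phase $n$, all cells are exposed.

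Let $\varphi$ be an integer-valued step function and $J$ an interval. Let $\varphi_J^{\uparrow}$ be the nondecreasing rearrangement of $\varphi$ on $J$, with its domain rescaled to $[0,1]$. The \emph{trimmed mean} of $\varphi$ on $J$ is
$$T_J(\varphi)=2\int_{1/4}^{3/4}\varphi_J^{\uparrow}(t)\,dt.$$
It is monotone in $\varphi$, and $T_J(\varphi+q)=T_J(\varphi)+q$ for every integer $q$.

When a cell $J$ becomes exposed, the labeling rule below gives it a permanent \emph{offset} $\theta_J\in[0,1)$. The \emph{reading} of an exposed cell in phase $i$ is the integer
$$g_J=\lfloor T_J(f_{i-1})+\theta_J\rfloor.$$

\subparagraph*{Epochs:}
A bounded gap $(a,b)$ has \emph{level} $k$ if $16\cdot2^k\le b-a<32\cdot 2^k$. Note that $0\le k<\Lambda$. We group the bounded gaps that occur over time into \emph{epochs}. Each initial bounded gap starts an epoch. When the last free server of a site is used, two gaps merge. If the merged gap is bounded and one of its two parts has the same level as the merged gap, then it continues the epoch of that part. At most one part can have this property. Any other bounded merged gap starts a new epoch. An epoch is thus a nested sequence of gaps of one level, and the epochs that contain a given point have strictly increasing levels.

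For an epoch of level $k$, put $h=2^k$. Let $p$ be a multiple of $h$ nearest to the midpoint of its first gap, and set $u=p-h$ and $v=p+h$. Every gap $(a,b)$ of the epoch satisfies
\begin{equation}\label{eq:geom}
u-a\ge6h,\qquad b-v\ge 6h,\qquad b-a<32h.
\end{equation}
An edge belongs to the epoch if its request arrives inside the current gap of the epoch. Such an edge is \emph{crossing} if it is a right edge with request $r\le v$, or a left edge with request $r\ge u$. Otherwise it is \emph{outer}.

\subparagraph*{The matching rule:}
A request $r$ is matched by the first of the following cases that applies. In (M2)--(M4), $r$ lies in a bounded gap $(a,b)$, and $k,p,u,v$ refer to the epoch of this gap.
\begin{enumerate}[label=(M\arabic*)]
\item If there is a free server at $r$, use it. If $r$ is in an unbounded gap, use a server at the finite endpoint of the gap.
\item If $r<u$ and the epoch already has a crossing left edge, match $r$ to $a$. If $r>v$ and the epoch already has a crossing right edge, match $r$ to $b$.
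\item If $r\le p$, let $J$ be the leftmost exposed level $k$ cell inside $(r,b)$. Match $r$ to $b$ if $g_J<0$, and to $a$ otherwise.
\item If $r>p$, let $J$ be the rightmost exposed level $k$ cell inside $(a,r)$. Match $r$ to $a$ if $g_J>0$, and to $b$ otherwise.
\end{enumerate}
In (M3), the cell $(p,v)$ is exposed by~\eqref{eq:geom}. Hence $J$ exists, and it starts at the first multiple of $h$ that is at least $\max\{r,a+h\}$. Its right endpoint is therefore at most $\min\{v,r+3h\}$. Likewise, in (M4) the left endpoint of $J$ is at least $\max\{u,r-3h\}$.

\subparagraph*{The labeling rule:}
Each cell will get a \emph{label} $\lambda_J\in\{0,1\}$, and its offset will be $\theta_J=(1-\lambda_J)/2$. Define $\chi(c)=2\,\dist(c,\Z)\in[0,1]$. For every real $c$,
\begin{equation}\label{eq:safe}
\dist(c+\theta_J,\Z)=\tfrac12\bigl(1-|\chi(c)-\lambda_J|\bigr).
\end{equation}
So rounding near $c$ is stable as long as $|\chi(c)-\lambda_J|$ is bounded away from one.

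For each $m\in\{1,2,4,\dots,H\}$, cut the tree of cells into layers consisting of the levels $jm,\dots,(j+1)m-1$. Each layer is a collection of complete binary trees. We call these trees the \emph{windows of height $m$} and denote the set of them by $\W_m$. A window of height one is a single cell. For $m<H$, each $X\in\W_m$ lies in a unique window $X^+\in\W_{2m}$. For $X\in\W_H$, we let $X^+$ be a \emph{dummy} window containing all cells.

Let $\sigma\ge1$ be an integer constant, to be fixed in Section~\ref{sec:analysis}, and let
$$\gamma_m=\tfrac12+\tfrac14m^{-1/4}.$$
Every window $X$ stores an \emph{estimate} $\eta_X\in[0,1]$ and a \emph{bit} $\beta_X$. Both are initially zero, and for the dummy they remain zero. At the start of each phase, and once more after phase $n$, we process the newly exposed cells by increasing level, and from left to right within a level. Processing a cell $J$ of level $k$ is one \emph{step}, and consists of the following.
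\begin{enumerate}
\item For each $m$ and each $X\in\W_m$ of which $J$ is a leaf, send $X$ the \emph{report}
$$\rho_m(J)=2^{-\sigma m}\sum_{K}\chi\bigl(T_K(\varphi)\bigr).$$
Here $\varphi$ is the current flow, and $K$ ranges over the $2^{\sigma m}$ dyadic subintervals of $J$ of level $k-\sigma m$ (this level may be negative). If the number of reports received by $X$ is now one of $1,2,4,\dots$, reset $\eta_X$ to their mean.
\item Recompute all bits in order of decreasing height. For $X\in\W_m$, set $\beta_X=\beta_{X^+}$ if $|\eta_X-\beta_{X^+}|\le\gamma_m$, and $\beta_X=1-\beta_{X^+}$ otherwise.
\item Set $\lambda_J$, permanently, to the current bit of the window $\{J\}$.
\end{enumerate}
Two invariants hold after every step. The second uses $\gamma_m\ge1/2$.
\begin{enumerate}[label=(I\arabic*)]
\item All descendants of a processed cell have been processed.
\item $|\eta_X-\beta_X|\le\gamma_m$ for every $X\in\W_m$.
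\end{enumerate}

\subparagraph*{Notations:}
Fix a complete run of the algorithm. For a dyadic interval $J$, let
$$c_J=T_J(f),\qquad y_J=\chi(c_J).$$
For a cell $J$, define its \emph{target} $z_J=\lfloor c_J+\theta_J\rfloor$. Let $c_k$, $y_k$ and $z_k$ be the step functions that take these values on the intervals of level $k$, with $z_k=0$ outside $U$. Since $f$ vanishes on three quarters of $U$, we have $c_U=0$ and hence $z_\Lambda=0$. The analysis centers on the quantities
$$V_m=\sum_{j\in\Z}\|c_{jm}-c_{(j+1)m}\|,\qquad
Z=\sum_{k=0}^{\Lambda-1}\|z_k-z_{k+1}\|=\sum_{\text{cells }J\ne U}|J|\,|z_J-z_{\widehat J}|.$$

\section{Properties of the Algorithm}\label{sec:properties}

We first bound $V_m$ in terms of the optimal cost. We then bound the online cost in terms of $Z$. Finally, we bound the total length of the cells whose label differs from their parent's.

\subsection{Trimmed Means of the Optimal Flow}\label{sec:means}

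\begin{lemma}\label{lem:means}
For every integer $1\le m\le H$, we have $V_m\le20\sqrt{L/m}\,\|f\|$. Furthermore, $\sum_{j\in\Z}\|y_{jH}\|\le8\|f\|$.
\end{lemma}
\begin{proof}
Consider the level sets $\{f\ge q\}$ and $\{f\le-q\}$ for integers $q\ge1$. Their lengths sum to $\|f\|$. Let $\kappa(t)=\min\{1,\max\{0,2t-\frac12\}\}$. This function is $2$-Lipschitz, vanishes on $[0,\frac14]$, and has $\kappa(1)=1$. Writing $f_J^\uparrow$ as a signed sum of the indicators of its level sets gives
\begin{equation}\label{eq:layers}
c_J=\sum_{q\ge1}\kappa\Bigl(\frac{|J\cap\{f\ge q\}|}{|J|}\Bigr)-\sum_{q\ge1}\kappa\Bigl(\frac{|J\cap\{f\le -q\}|}{|J|}\Bigr).
\end{equation}
Fix a level set $E$ with $|E|>0$. Let $d_k(x)$ be the density of $E$ in the level $k$ dyadic interval containing $x$, and let $\kappa_k=\kappa\circ d_k$. If $2^k\ge4|E|$, then $\kappa_k=0$. Also, $\kappa_k=\mathbf 1_E$ on every level $k$ interval that contains no site, so
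\begin{equation}\label{eq:fine}
\|\kappa_k-\mathbf 1_E\|\le \ell\,2^k.
\end{equation}

We now bound $\sum_j\|\kappa_{jm}-\kappa_{(j+1)m}\|$. The terms with $2^{jm}\ge4|E|$ vanish. By~\eqref{eq:fine}, the terms with $2^{(j+1)m}\le|E|/\ell$ sum to at most $4|E|$. For the remaining terms, $jm$ lies in an open interval of length $L+m$, so there are at most $L/m+2\le5L/m$ of them.

Since $\|d_k\|=|E|$, the set $\{d_k>\frac14\}$ has length at most $4|E|$. Thus $\kappa_{jm}-\kappa_{(j+1)m}$ is supported on a set of length at most $8|E|$, and the Cauchy--Schwarz inequality gives
$$\|\kappa_{jm}-\kappa_{(j+1)m}\|\le2\sqrt{8|E|}\;\|d_{jm}-d_{(j+1)m}\|_2.$$
The functions $d_k$ are orthogonal projections of $\mathbf 1_E$ onto nested subspaces of $L^2(\mathbb{R})$. Hence $\sum_j\|d_{jm}-d_{(j+1)m}\|_2^2\le|E|$. Applying Cauchy--Schwarz to the remaining terms, and using $m<2L$, we obtain
$$\sum_j\|\kappa_{jm}-\kappa_{(j+1)m}\|\le4|E|+2\sqrt{8|E|}\sqrt{5L/m}\sqrt{|E|}\le20\sqrt{L/m}\,|E|.$$
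Summing over $E$ and using~\eqref{eq:layers} proves the first claim.

By~\eqref{eq:layers}, $y_k$ is at most twice the sum of $\dist(\kappa_k,\Z)$ over all level sets. Fix $E$ again, and consider $\sum_j\|\dist(\kappa_{jH},\Z)\|$. The terms with $2^{jH}\ge4|E|$ vanish. By~\eqref{eq:fine}, those with $2^{jH}\le|E|/\ell$ sum to at most $2|E|$. Since $H\ge L$, at most one term remains, and it is at most $\|\kappa_{jH}\|\le2|E|$. The second claim follows.
\end{proof}

\subsection{Cost of the Matching Rule}\label{sec:cost}

The results of this subsection hold for arbitrary offsets in $[0,1)$.

\subparagraph*{Range of an epoch:}
For an epoch of level $k$, let $z^-$ and $z^+$ be the smallest and largest targets of the level $k$ cells that meet its last gap. We call $[z^-,z^+]$ the \emph{range} of the epoch and $\omega=z^+-z^-$ its \emph{width}. The next lemma shows that an edge can push the residual away from the range only on a short segment.

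\begin{lemma}\label{lem:direction}
Let a request $r$ arrive in a gap $(a,b)$ of an epoch, and let $e$ be the residual just before $r$ is matched.
\begin{enumerate}[label=(\roman*)]
\item If the new edge is an outer right edge, then $e\ge z^-+1$ on $(r,b)$. If it is a crossing right edge, then $e\ge z^-+1$ on $(\min\{v,r+3h\},b)$.
\item If the new edge is an outer left edge, then $e\le z^+-1$ on $(a,r)$. If it is a crossing left edge, then $e\le z^+-1$ on $(a,\max\{u,r-3h\})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J$ be the cell read in (M3) or (M4), if there is one. Then $z_J\in[z^-,z^+]$. Since $f$ is the current flow plus $e$, and $T_J$ is monotone and commutes with adding integers,
\begin{equation}\label{eq:sandwich}
g_J+\min_Je\le z_J\le g_J+\max_Je.
\end{equation}
We prove (i) by considering the rule that creates the right edge.

In (M3), the edge is crossing and $g_J\le-1$. By~\eqref{eq:sandwich}, $\max_Je\ge z^-+1$. By (F1), $e\ge z^-+1$ between $J$ and $b$. The right endpoint of $J$ is at most $\min\{v,r+3h\}$, as required.

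In (M4), we have $g_J\le0$, so $\max_Je\ge z^-$. The cell $J$ lies to the left of the pending request $r$. By (F1), $e\ge z^-+1$ on all of $(r,b)$. This suffices whether the edge is crossing or outer.

In (M2), the edge is outer, and the epoch has an earlier crossing right edge. By the two cases above, $e(v+)\ge z^-$ just after the most recent such edge. Only crossing right edges lower $e(v+)$, so this inequality still holds. Since $r>v$ is pending, (F1) gives $e\ge z^-+1$ on $(r,b)$.

The proof of (ii) is the mirror image, using the left inequality of~\eqref{eq:sandwich}.
\end{proof}

\subparagraph*{The potential:}
Let $I(x)$ be the range of the epoch whose current gap contains $x$. In an unbounded gap, let $I(x)=\{0\}$. Define
$$\Phi=\int\dist\bigl(e(x),I(x)\bigr)\,dx.$$
In each phase, the new edge first changes $e$, and then a merge may change $I$.

\begin{lemma}\label{lem:epoch}
Let $\Delta$ be the net decrease in $\Phi$ caused by the edges of an epoch. The total cost of these edges is at most $22\Delta+296h\omega$.
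\end{lemma}
\begin{proof}
Call a crossing right edge \emph{good} if $e(v+)>z^+$ just before it is added. Call a crossing left edge good if $e(u-)<z^-$ just before it is added. The other crossing edges are \emph{bad}.

Only a left edge with $r>v$ can raise $e(v+)$, and (M2) forbids such edges after the first crossing right edge. So the values of $e(v+)$ just before successive crossing right edges strictly decrease. By Lemma~\ref{lem:direction}, they are integers that are at least $z^-+1$. Hence at most $\omega$ right edges are bad. In the same way, at most $\omega$ left edges are bad.

By Lemma~\ref{lem:direction}, a crossing edge increases the integrand of $\Phi$ only on a segment of length at most $3h$, and there by at most one. By (F1), a good edge decreases the integrand by one on all of $(v,b)$ or all of $(a,u)$. Each of these has length at least $6h$. So a good edge lowers $\Phi$ by at least $3h$, and a bad edge raises it by at most $3h$. An outer edge does not increase the integrand anywhere. Let $N$ be the number of crossing edges, and let $\Pi\ge0$ be the decrease in $\Phi$ due to outer edges. Then
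\begin{equation}\label{eq:drop}
\Delta\ge3hN-12h\omega+\Pi.
\end{equation}

The crossing edges cost at most $32hN$. To bound the cost of the outer edges, fix a point $x<u$ and consider the period during which it lies in a gap of the epoch. Let $\bar e(x)$ be the point of $[z^-,z^+]$ nearest to $e(x)$. An outer edge over $x$ is a left edge. By Lemma~\ref{lem:direction}, it either lowers $\dist(e(x),I(x))$ by one or raises $\bar e(x)$ by one. Only crossing edges can lower $\bar e(x)$, each by at most one, so the second alternative occurs at most $\omega+N$ times. The case $x>v$ is symmetric, and no outer edge meets $(u,v)$. Integrating over the last gap, the outer edges cost at most $\Pi+32h(\omega+N)$.

The total cost is therefore at most $\Pi+64hN+32h\omega\le22(3hN+\Pi)+32h\omega$. Now apply~\eqref{eq:drop}.
\end{proof}

\begin{lemma}\label{lem:cost}
$\wt(M)\le22\|f\|+4044Z$.
\end{lemma}
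\begin{proof}
Let $\Gamma$ be the sum of $h\omega$ over all epochs. We first show that $\Gamma\le4Z$. Let $\nu_k$ be the sum of the absolute values of the jumps of $z_k$ inside $U$. The last gaps of distinct level $k$ epochs are disjoint, so the widths of these epochs sum to at most $\nu_k$. Since $z_k-z_{k+1}$ is constant on each level $k$ cell,
$$\nu_k\le\nu_{k+1}+2^{1-k}\|z_k-z_{k+1}\|,\qquad \nu_\Lambda=0.$$
Consequently,
$$\Gamma\le\sum_k2^k\nu_k\le\sum_{j<\Lambda}\ \sum_{k\le j}2^{k+1-j}\|z_j-z_{j+1}\|\le4Z.$$

At the end of the run, $\Phi=0$. So the net decrease in $\Phi$ caused by all edges equals its initial value plus the net increase caused by merges. Points that start in an unbounded gap contribute to neither. Any other point $x$ that is not a site passes through epochs of levels $k_1<\dots<k_q$ and then into an unbounded gap. Let $I_j$ and $\omega_j$ be the ranges and widths of these epochs, and put $k_{q+1}=\Lambda$ and $I_{q+1}=\{0\}$. Then $z_{k_j}(x)\in I_j$ for every $j$. For any real $t$,
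$$\dist(t,I_{j+1})\le|t-z_{k_{j+1}}(x)|\le\dist(t,I_j)+\omega_j+|z_{k_j}(x)-z_{k_{j+1}}(x)|.$$
Write $\zeta(x)=\sum_{k<\Lambda}|z_k(x)-z_{k+1}(x)|$. The merges raise the integrand at $x$ by at most $\zeta(x)+\sum_j\omega_j$. Its initial value is at most $|f(x)-z_{k_1}(x)|\le|f(x)|+\zeta(x)$. Integrating, the net decrease caused by all edges is at most $\|f\|+2Z+32\Gamma$.

It remains to consider the edges created by (M1). If $r$ lies in a gap $(-\infty,b)$, then $e\ge1$ on $(r,b)$. If $r$ lies in a gap $(a,\infty)$, then $e\le-1$ on $(a,r)$, because there are as many pending requests as free servers. So each edge created by (M1) lowers $\Phi$ by exactly its cost. Together with Lemma~\ref{lem:epoch}, this gives
\[\wt(M)\le22(\|f\|+2Z+32\Gamma)+296\Gamma\le22\|f\|+4044Z.\qedhere\]
\end{proof}

\subparagraph*{A randomized version:}
Suppose we omit the labeling rule and give all cells the same offset $\theta$, drawn uniformly from $[0,1)$. For any reals $c$ and $c'$, the expectation of $|\lfloor c+\theta\rfloor-\lfloor c'+\theta\rfloor|$ is $|c-c'|$. Against an oblivious adversary, $f$ does not depend on $\theta$, so $\mathbb{E}[Z]\le V_1$. Lemmas~\ref{lem:means} and~\ref{lem:cost} then give $\mathbb{E}[\wt(M)]\le O(\sqrt{\log\ell})\,\wt(M_{\opt})$. The rest of the paper shows that the labeling rule achieves this bound deterministically.

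\subsection{Stability of the Labels}\label{sec:labels}

\subparagraph*{Mass and dissent:}
Number the steps of the labeling rule consecutively. The \emph{mass} $\mu_X(\tau)$ of a window $X$ is the total length of its leaves that have been processed by the end of step $\tau$. It is nondecreasing in $\tau$, and it is at most the length $|X|$ of the root of $X$. We say that $X$ \emph{dissents} when $\beta_X\ne\beta_{X^+}$. Let $D_X$ be the largest value of $\mu_X(\tau)$ over the steps $\tau$ after which $X$ dissents, and let $D_X=0$ if there is no such step. Sums over windows exclude the dummy.

\begin{lemma}\label{lem:changes}
The cells $J\ne U$ with $\lambda_J\ne\lambda_{\widehat J}$ satisfy $\sum_J|J|\le4\sum_XD_X$.
\end{lemma}
\begin{proof}
Let such a cell $J$ be processed in step $\tau$, and its parent in step $\tau'>\tau$. Let $Y$ be the smallest window, possibly the dummy, that contains both. If neither (a) nor (b) below holds, then $\lambda_J$ and $\lambda_{\widehat J}$ are the values of $\beta_Y$ after steps $\tau$ and $\tau'$. So one of the following three cases applies.

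\emph{(a) A window $X$ containing $J$ but not $\widehat J$ dissents after step $\tau$.} Then $J$ is the root of $X$. By (I1), $|J|=\mu_X(\tau)\le D_X$. These cells contribute at most $\sum_XD_X$.

\emph{(b) A window $X$ containing $\widehat J$ but not $J$ dissents after step $\tau'$.} Then $\widehat J$ is a leaf of $X$. The leaves of $X$ that are processed in steps after which $X$ dissents have total length at most $D_X$, and so do their children. These cells also contribute at most $\sum_XD_X$.

\emph{(c) The bit $\beta_Y$ changes in a step $t$ with $\tau<t\le\tau'$.} Let $X\supseteq Y$ be the largest window whose bit changes in step $t$, and charge $J$ to the pair $(X,t)$. The bit $\beta_{X^+}$ does not change in this step. Hence $\eta_X$ does change, and $X$ dissents either just before or just after the step. In both cases, $\mu_X(t-1)\le D_X$.

Every cell charged to $(X,t)$ belongs to $X$ and was processed before step $t$, while its parent was not. By (I1), these cells are disjoint, and all leaves of $X$ inside them were processed before step $t$. Their total length is thus at most $\mu_X(t-1)$. The estimate $\eta_X$ changes only when $X$ receives its $2^i$th report for some $i$, and then $\mu_X(t-1)$ is $2^i-1$ times the length of a leaf. These values at least double with $i$, so those that are at most $D_X$ sum to at most $2D_X$. The cells of case (c) therefore contribute at most $2\sum_XD_X$.
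\end{proof}

\subparagraph*{Error of a window:}
Let $X\in\W_m$ occupy the levels $jm,\dots,(j+1)m-1$. Its \emph{reference value} $\bar y_X$ is the constant value of $y_{(j+1)m}$ on its root. The dummy has reference value zero. Define
$$\mathrm{err}(X)=\sum_{J\text{ a leaf of }X}|J|\,|\rho_m(J)-\bar y_X|,$$
and let
$$Q_m=\sum_{X\in\W_m}\mathrm{err}(X),\qquad P_m=\sum_{X\in\W_m}|X|\,|\bar y_X-\bar y_{X^+}|.$$
We also set $Q_{2H}=0$ and $\delta_m=\gamma_m-\gamma_{2m}=\frac14(1-2^{-1/4})m^{-1/4}$.

\begin{lemma}\label{lem:dissent}
For every height $m$, we have $\sum_{X\in\W_m}D_X\le(6Q_m+3P_m+12Q_{2m})/\delta_m$.
\end{lemma}
\begin{proof}
Once a window has received a report, its estimate is always the mean of at least half of the reports received so far. Its leaves have equal length. So after every step $\tau$,
\begin{equation}\label{eq:estimate}
\mu_X(\tau)\,|\eta_X-\bar y_X|\le2\,\mathrm{err}(X).
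\end{equation}
For each $X\in\W_m$ with $D_X>0$, fix a step $\tau_X$ after which $X$ dissents and has mass $D_X$. At that moment $|\eta_X-\beta_{X^+}|>\gamma_m$. Also $|\eta_{X^+}-\beta_{X^+}|\le\gamma_{2m}$, by (I2) or because $X^+$ is the dummy. Hence $|\eta_X-\eta_{X^+}|>\delta_m$, and one of the following holds at that moment.
\begin{itemize}
\item $|\eta_X-\bar y_X|>\delta_m/3$. By~\eqref{eq:estimate}, $D_X\le6\,\mathrm{err}(X)/\delta_m$. These windows contribute at most $6Q_m/\delta_m$.
\item $|\bar y_X-\bar y_{X^+}|>\delta_m/3$. Since $D_X\le|X|$, these windows contribute at most $3P_m/\delta_m$.
\item $|\eta_{X^+}-\bar y_{X^+}|>\delta_m/3$. Then $X^+$ is not the dummy. Consider all windows $X$ of this kind with the same $X^+=Y$, and let $\tau$ be the latest of their steps $\tau_X$. By~\eqref{eq:estimate}, $\mu_Y(\tau)\le6\,\mathrm{err}(Y)/\delta_m$. After step $\tau$, the height $m$ windows in the lower half of $Y$ have total mass $\mu_Y(\tau)$. By (I1), the single height $m$ window forming its upper half has mass at most $\mu_Y(\tau)$. So the values $D_X$ under consideration sum to at most $2\mu_Y(\tau)$. Summed over all $Y$, these windows contribute at most $12Q_{2m}/\delta_m$.\qedhere
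\end{itemize}
\end{proof}

\section{Analysis for the Line Metric}\label{sec:analysis}

We now bound $P_m$ and $Q_m$, then bound $Z$, and conclude with Lemma~\ref{lem:cost}.

\subparagraph*{Accuracy of the reports:}
Reports are computed from the online flow, whereas reference values are defined by $f$. On a subinterval of an exposed cell, the two flows differ by an integer constant unless a pending request lies in that subinterval. Such a request is far from every free server, so we can charge the error to its edge.

\begin{lemma}\label{lem:reports}
For every height $m$,
$$P_m\le40\sqrt{L/m}\,\|f\|\qquad\text{and}\qquad Q_m\le40(\sigma+1)\sqrt{L/m}\,\|f\|+2^{1-\sigma m}\wt(M).$$
\end{lemma}
\begin{proof}
Let $X\in\W_m$ have its leaves at level $jm$, and suppose $m<H$. If $j$ is odd, then $\bar y_X=\bar y_{X^+}$. If $j$ is even, these two numbers are the values of $y_{(j+1)m}$ and $y_{(j+2)m}$ on the root of $X$. Since $\chi$ is $2$-Lipschitz, $P_m\le2V_m$. For $m=H$ we have $P_H\le\sum_j\|y_{jH}\|$. In both cases, the bound on $P_m$ follows from Lemma~\ref{lem:means} and $H<2L$.

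Now let $m$ be any height, and let $J$ be a leaf of $X\in\W_m$, of level $k=jm$. Call an interval $K$ in the definition of $\rho_m(J)$ \emph{spoiled} if it contains a request that is pending when $J$ is processed. If $K$ is not spoiled, then by (F1) the current flow $\varphi$ differs from $f$ on $K$ by an integer constant, and so $\chi(T_K(\varphi))=y_K$. All values of $\chi$ lie in $[0,1]$. Therefore
$$|J|\,|\rho_m(J)-\bar y_X|\le\int_J|y_{(j-\sigma)m}-y_{(j+1)m}|\,dx+\sum_{K\text{ spoiled}}|K|.$$
Sum this over all leaves of all windows of height $m$. By the triangle inequality, the integrals sum to at most $2(\sigma+1)V_m$, which Lemma~\ref{lem:means} bounds.

Suppose $r_i$ spoils an interval for a leaf $J$ of level $k$. When $J$ was processed, it was exposed and $s_i$ was free. Hence $|r_i-s_i|\ge2^k$. For the given $m$ and each $k$, the request $r_i$ spoils at most one interval, of length $2^{k-\sigma m}$. The lengths of the intervals it spoils thus sum to at most $2^{1-\sigma m}|r_i-s_i|$. Summing over $i$ completes the proof.
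\end{proof}

\subparagraph*{Variation of the targets:}
The targets of a cell and its parent can differ for three reasons: the trimmed means are far apart, the parent's trimmed mean is close to a rounding threshold, or the labels differ.

\begin{lemma}\label{lem:targets}
$Z\le17V_1+8Q_1+4\sum_XD_X$.
\end{lemma}
\begin{proof}
For a cell $J\ne U$, let $z'_J=\lfloor c_{\widehat J}+\theta_J\rfloor$. Then $|z'_J-z_{\widehat J}|\le1$, and $z'_J=z_{\widehat J}$ if $\lambda_J=\lambda_{\widehat J}$. By Lemma~\ref{lem:changes},
$$\sum_J|J|\,|z'_J-z_{\widehat J}|\le4\sum_XD_X.$$

It remains to bound $\sum_J|J|\,|z_J-z'_J|$. If $|c_J-c_{\widehat J}|\ge1/16$, then
$$|z_J-z'_J|\le|c_J-c_{\widehat J}|+1\le17|c_J-c_{\widehat J}|.$$
These cells contribute at most $17V_1$.

Suppose instead that $|c_J-c_{\widehat J}|<1/16$ and $z_J\ne z'_J$. Then $|z_J-z'_J|=1$ and $\dist(c_{\widehat J}+\theta_J,\Z)<1/16$. By~\eqref{eq:safe}, $|y_{\widehat J}-\lambda_J|>7/8$. When $J$ is labeled, the window $\{J\}$ has estimate $\rho_1(J)$, so (I2) gives $|\rho_1(J)-\lambda_J|\le\gamma_1=3/4$. The reference value of this window is $y_{\widehat J}$. Hence
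$$\mathrm{err}(\{J\})=|J|\,|\rho_1(J)-y_{\widehat J}|>|J|/8,$$
and these cells contribute at most $8Q_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Below, $C_1,C_2,C_3$ are absolute constants that do not depend on $\sigma$, and $m$ ranges over $1,2,4,\dots,H$. Since $1/\delta_m=O(m^{1/4})$, Lemmas~\ref{lem:targets} and~\ref{lem:dissent} give
$$Z\le17V_1+C_1\sum_mm^{1/4}(P_m+Q_m).$$
Substituting the bounds of Lemmas~\ref{lem:means} and~\ref{lem:reports},
$$Z\le C_2\,\sigma\sqrt L\,\|f\|\sum_mm^{-1/4}+C_2\,\wt(M)\sum_mm^{1/4}2^{-\sigma m}.$$
The first sum is a convergent geometric series, because $m$ ranges over powers of two. The second is at most $2^{-\sigma}\sum_mm^{1/4}2^{1-m}=O(2^{-\sigma})$. Lemma~\ref{lem:cost} now yields
$$\wt(M)\le C_3\,\sigma\sqrt L\,\|f\|+C_3\,2^{-\sigma}\,\wt(M).$$
Fix the constant $\sigma$ so that $C_3\,2^{-\sigma}\le1/2$. Since $\|f\|=\wt(M_{\opt})$ and $L=\log_2(4\ell)$, we conclude that
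\[\wt(M)\le2C_3\,\sigma\sqrt{\log_2(4\ell)}\;\wt(M_{\opt}).\qedhere\]
\end{proof}

\subparagraph*{Running time:}
The tree of cells need not be stored. A phase uses at most one label, and this label can be computed on demand from the history of the run. A report is zero unless the reporting cell contains a site. So each window has at most $\ell$ nonzero reports, each a sum of at most $\ell$ nonzero terms. In any phase, the exposed cells of a given level form at most one consecutive run per gap. We can therefore count the leaves of a window that are processed before any given cell, and this determines the estimates. For rational inputs, the algorithm thus runs in time polynomial in the input length.

\end{document}
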